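# The Labusch law for an elastic line in a weak random medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** A curve in the plane moves by curvature under a constant force $F$ through randomly placed obstacles of strength $\alpha$ and density $c$. We prove that, throughout the collective regime $\alpha\ll c\ll1$, the force needed to set the curve in motion exceeds the mean resistance of the medium by $(\Lambda+o(1))\,\alpha^{4/3}c^{2/3}$. This is the law predicted by Labusch in 1970. Below this value the curve is pinned, and above it the curve advances at positive speed.

The result extends to general isotropic media with finite range of dependence. The constant $\Lambda\in(0,\infty)$ depends only on the covariance of the medium, and is the maximal acceleration in an explicit stochastic flow.

## 1 Introduction

Let $\zeta:\mathbb R^2\to\mathbb R$ be a smooth stationary random function with bounded derivatives. Let $\Omega(\tau)$ be a region that equals the half-plane $\{y<0\}$ at time $\tau=0$ and whose boundary moves with outward normal velocity
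$$V=-\kappa+F+\zeta, \tag{1.1}$$
where $\kappa$ is the curvature and $F$ is a constant. This is the line tension model of a dislocation, in which $\Omega$ is the slipped region, $F$ is the applied stress and $\zeta$ is the force exerted by impurities. To be precise, $\Omega(\tau)=\{\phi(\tau,\cdot)>0\}$, where $\phi$ is the viscosity solution of
$$\partial_\tau\phi=|\nabla\phi|\Big(\operatorname{div}\frac{\nabla\phi}{|\nabla\phi|}+F+\zeta\Big),\qquad \phi(0,x,y)=\max\{-1,\min\{1,-y\}\}. \tag{1.2}$$

We call the line *pinned* if almost surely there is a Lipschitz function whose graph lies above $\{\phi(\tau,\cdot)\ge0\}$ for all $\tau$. We call it *ballistic* if there is $v>0$ such that almost surely, for all large $\tau$, the set $\Omega(\tau)$ contains a closed curve surrounding the disc of radius $v\tau$ about the origin. This allows the line to leave loops behind it. The two properties exclude each other and are monotone in $F$, so
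$$F_{\rm pin}=\sup\{F:\text{pinned}\}\ \le\ F_{\rm bal}=\inf\{F:\text{ballistic}\}.$$
Our aim is to find both thresholds when the medium is weak.

There is a classical heuristic. For obstacles of unit size, strength $\alpha$ and density $c$, the force on a straight segment of length $L$ fluctuates by $\alpha\sqrt{cL}$. Line tension resists a unit displacement with a force $1/L$. These balance at $L=(\alpha^2c)^{-1/3}$, which suggests a threshold of order $L^{-2}=\alpha^{4/3}c^{2/3}$. This is Labusch's law of solid solution hardening [La], and the one-dimensional case of the collective pinning theory of Larkin and Ovchinnikov [LO]. It is expected when such a segment meets many obstacles, that is, when $\alpha\ll c$.

In this article we prove the law and identify its constant.

### 1.1 Randomly placed obstacles

Let $\chi\not\equiv0$ be a smooth radial function supported in the disc of radius $1/8$. Take a Poisson process of intensity $c$ and, to prevent overlaps, delete every point that has another within distance $1/4$. Call the resulting set $\Pi$ and put
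$$\zeta=\alpha\sum_{z\in\Pi}\chi(\cdot-z),\qquad \Gamma(v)=\int_{\mathbb R}(\chi*\chi)(x,v)\,dx .$$

Let $W$ be the centred Gaussian field with $\mathbf E\,W(t,v)W(t',v')=\min\{t,t'\}\,\Gamma(v-v')$, and consider the stochastic flow
$$dq=p\,dt,\qquad dp=-W(dt,q). \tag{1.3}$$
Let $A_T$ be the supremum of $p_t$ over $t\le T$ and over all initial conditions in $Q=[-\frac12,\frac12]^2$. Define
$$\Lambda=\Lambda(\Gamma)=\inf\Big\{a:\ \limsup_{T\to\infty}T^{-1}\log\mathbf P(A_T>aT)<0\Big\}. \tag{1.4}$$

**Theorem 1.1.** *For this medium:*

*(i) $0<\Lambda<\infty$.*

*(ii) As $c\to0$ and $\alpha/c\to0$,*
$$\frac{F_{\rm pin}+\mathbf E\zeta(0)}{\alpha^{4/3}c^{2/3}}\to\Lambda\qquad\text{and}\qquad\frac{F_{\rm bal}+\mathbf E\zeta(0)}{\alpha^{4/3}c^{2/3}}\to\Lambda .$$

**Remark 1.2.** If $\int\chi=0$, then $\mathbf E\zeta(0)=0$. No rate is required in $\alpha/c\to0$. When $\alpha$ is comparable to $c$, one expects a crossover to Friedel's law $\alpha^{3/2}c^{1/2}$ [Fr].

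**Remark 1.3.** For each fixed initial condition, $p_t$ is a Brownian motion. Thus $\Lambda$ is determined by exceptional orbits whose initial conditions depend on the future of the noise.

### 1.2 General weak media

The medium need not consist of separate obstacles.

**Theorem 1.4.** *Let $\zeta_0\not\equiv0$ be a smooth centred random field, with $\zeta_0$ and each of its derivatives bounded by a deterministic constant. Suppose that its law is invariant under isometries, and that its restrictions to sets at distance at least $1$ are independent. Let $\Gamma(v)=\int\mathbf E\,\zeta_0(0,0)\zeta_0(x,v)\,dx$. Then $0<\Lambda(\Gamma)<\infty$, and for $\zeta=\alpha\zeta_0$ both thresholds equal $(\Lambda(\Gamma)+o(1))\alpha^{4/3}$ as $\alpha\to0$.*

Both theorems follow from an abstract version stated in Section 2. They show that any interval of forces with neither pinned nor ballistic behaviour is negligible on the Labusch scale. We do not claim that this interval is empty for a fixed medium, and we do not treat interfaces of higher dimension.

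### 1.3 Previous results

Much of the rigorous theory concerns the linearization of (1.1), the quenched Edwards–Wilkinson equation. Dirr, Dondl and Scheutzow [DDS] proved pinning at small positive force, and motion at large force was studied in [CDL, DS]. Bodineau and Teixeira [BT] gave a finite-size criterion for positive speed. Dondl and Jesenko [DJ] proved pinning in certain media of mean zero. For a linearized Gaussian model, Fyodorov, Le Doussal, Rosso and Texier [FLRT] derived an upper bound on the threshold by counting equilibria.

For curvature-driven lines, the closest work is that of Courte, Dondl and Ortiz [CDO]. They prove upper and lower bounds of order $c^{1/2}$ for dilute obstacles of fixed strength, which is the opposite regime to ours. The homogenization theorem of Armstrong and Cardaliaguet [AC] requires forcing of one sign. Fischer and Ingmanns [FI1, FI2] allow obstacles and give a sufficient criterion for ballistic motion. To our knowledge, neither bound of order $\alpha^{4/3}c^{2/3}$ was previously proved for (1.1), nor was the existence of a limiting constant.

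### 1.4 Outline of the article

The starting point is an idea of Kelly and Melbourne [KM]. When a slow equation depends on a fast variable in a general, non-product way, they integrate the entire vector field in time. This gives a path in a function space, which enters the equation through an evaluation map. Scalar estimates and an embedding theorem control the path, and a continuous solution map does the rest.

The equation for equilibria of (1.1) is a fast-slow system of this kind, with the abscissa as time. We write it as
$$dq=\psi_\varepsilon(p)\,dt,\qquad dp=-f\,dt-H(q)\,dW_\varepsilon ,$$
where $H(q)$ is evaluation at $q$. The method is pathwise, so it treats all initial conditions at once, as Remark 1.3 requires. (See also [BC] for convergence of flows.) Since $q$ is differentiable, we will not need the iterated integrals used in [KM].

Section 2 contains the abstract theorem and the results that we quote. Section 3 gives the pathwise theory, and Section 4 proves convergence to the stochastic flow. Section 5 contains the main new step, Theorem 5.4: at force exactly $\Lambda$, the limit flow has almost straight orbits with high probability. Sections 6 and 7 deduce pinning and ballistic motion.

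We borrow three further devices. These are the statistical tilt symmetry of [SVBO], the argument for linear growth in stochastic flows from [CSS, SS], and the gluing of local barriers by Lipschitz percolation from [DDS].

### 1.5 Notation

We write $C$ for positive constants that may change from line to line but do not depend on $\alpha$ or $c$. The closed disc with centre $z$ and radius $r$ is $B(z,r)$. The norm in $L^m(\mathbf P)$ is $\|\cdot\|_m$.

## 2 The abstract threshold result

Consider a sequence of random fields $\zeta$, together with numbers $\alpha>0$ and $c\in(0,1]$ such that $\alpha/c\to0$. We suppress the index of the sequence and write $\xi=\zeta-\mathbf E\zeta(0)$.

**Assumption 2.1.** Each $\zeta$ is smooth, and its law is invariant under isometries. Its restrictions to sets at distance at least $1$ are independent. There are constants $K_j$, the same along the sequence, such that
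$$|D^j\zeta|\le K_j\alpha\quad(j\ge0),\qquad \mathbf P\big(\zeta\not\equiv0\text{ on }[0,1]^2\big)\le K_0c .$$

**Assumption 2.2.** The functions $z\mapsto\alpha^{-2}c^{-1}\mathbf E\,\xi(0)\xi(z)$ converge pointwise to a function $\Sigma\not\equiv0$.

Set $\Gamma(v)=\int\Sigma(x,v)\,dx$ and
$$\varepsilon=(\alpha^2c)^{1/3},\qquad\nu=(\alpha/c)^{1/3}.$$
Then $\alpha=\varepsilon\nu$, $c=\varepsilon\nu^{-2}$ and $\varepsilon\le\nu^2\to0$. We say *eventually* to mean sufficiently far along the sequence.

**Theorem 2.3.** *Under Assumptions 2.1 and 2.2 we have $0<\Lambda(\Gamma)<\infty$. Fix $f\in\mathbb R$ and let $F=-\mathbf E\zeta(0)+f\varepsilon^2$.*

*(a) If $f<\Lambda$, then eventually the line is pinned.*

*(b) If $f>\Lambda$, then eventually the line is ballistic.*

*Proof of Theorems 1.1 and 1.4.* For Theorem 1.4 take $c=1$. In Theorem 1.1 the obstacles are disjoint, and $\zeta(z)$ depends only on the Poisson points in $B(z,3/8)$. This gives Assumption 2.1. The set $\Pi$ has intensity $c+O(c^2)$ and two-point intensity at most $c^2$. Hence Assumption 2.2 holds with $\Sigma=\chi*\chi$. ∎

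We record two consequences of the assumptions. First,
$$|\xi|\le C\alpha\,(c+1_{\{\zeta\ne0\}}),\qquad\mathbf E|D^j\xi|^2\le C_j\alpha^2c . \tag{2.1}$$
The functions in Assumption 2.2 therefore have uniformly bounded derivatives. They vanish outside $B(0,1)$, so they converge uniformly, and $\Gamma$ is smooth with compact support.

Second, $\hat\Sigma$ is continuous, radial, nonnegative and not identically zero, and $\hat\Gamma(k)=\hat\Sigma(0,k)$. Hence
$$\Gamma(0)-\Gamma(v)=\frac1{2\pi}\int(1-\cos kv)\hat\Gamma(k)\,dk>0\qquad(v\neq0). \tag{2.2}$$

We use the following standard facts about (1.2); see [BSS, Gi].

**(V1)** There is a unique bounded solution $\phi$ that is uniformly continuous on bounded time intervals. A bounded upper semicontinuous subsolution that lies below $\phi$ at some time stays below it. A bounded lower semicontinuous supersolution that lies above $\phi$ stays above it.

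**(V2)** Suppose that, in an open subset of space-time, a region is bounded by a smooth moving curve with $V\le-\kappa+F+\zeta$. Then every increasing affine function of the indicator of the closed region is a subsolution there. With the reverse inequality, the open region gives a supersolution.

We also use three facts about percolation on $\mathbb Z^2$.

**(P1)** [LSS] Given $k$ and $p<1$, there is $\delta>0$ such that every $k$-dependent site or bond percolation with marginals at least $1-\delta$ dominates independent percolation with parameter $p$.

**(P2)** [DDGHS] For independent site percolation with $p$ close to $1$, almost surely there are integers $j_i\ge2$, $i\in\mathbb Z$, such that $|j_{i+1}-j_i|\le1$ and every site $(i,j_i)$ is open.

**(P3)** [Gr, AP] For independent bond percolation with $p>1/2$, there is a constant $M$ for which the following holds almost surely. For all large $m$, the infinite cluster contains a circuit in $[-2m,2m]^2$ surrounding $[-m,m]^2$. Moreover, for each vertex $u$ of that cluster, all but finitely many of its vertices $u'$ are joined to $u$ by an open path of length at most $M|u'-u|$.

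## 3 Some pathwise theory

Let $\mathcal B=C^\infty(\mathbb R)$ with its usual topology. Let $\mathcal W$ be the Polish space of continuous paths $W:[0,\infty)\to\mathcal B$ with $W(0)=0$. We write $W(t,v)=W(t)(v)$, and $H(q)g=g(q)$ for $g\in\mathcal B$. For a $C^1$ path $q$, define
$$\int_s^tH(q)\,dW=W(t,q_t)-W(s,q_s)-\int_s^t\partial_vW(r,q_r)\,\dot q_r\,dr . \tag{3.1}$$
Summation by parts shows that this is the limit of the Riemann sums $\sum_iH(q_{t_i})(W(t_{i+1})-W(t_i))$. In particular, it depends only on the increments of $W$ in $[s,t]$. If $W$ is smooth, it equals $\int_s^t\partial_tW(r,q_r)\,dr$.

Let $\psi$ be $C^1$ with $\psi(0)=0$ and $1\le\psi'\le2$, and consider
$$dq=\psi(p)\,dt,\qquad dp=-f\,dt-H(q)\,dW . \tag{3.2}$$
We call $f$ the *force* and the solutions *orbits*. The *flow* is the map $(t,q_0,p_0)\mapsto(q_t,p_t)$.

**Proposition 3.1.** *Each initial condition has a unique orbit, which continues as long as $p$ stays bounded. The flow is continuous, and at each time it is injective and preserves area. Suppose that $W_n\to W$ in $\mathcal W$, that $\psi_n\to\psi$ in $C^1_{\rm loc}$, and that all orbits exist for all positive times. Then the flows converge locally uniformly.*

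*Proof.* In the variables $q$ and $r=p+W(t,q)$, equation (3.2) becomes
$$\dot q=\psi(r-W(t,q)),\qquad\dot r=-f+\partial_vW(t,q)\,\psi(r-W(t,q)).$$
This is an ordinary differential equation. Its right-hand side is divergence free, is $C^1$ in $(q,r)$, and depends continuously on $(W,\psi)$. The change of variables also preserves area. ∎

For $s\ge0$ and $g\in C^1$, put
$$W^{s,g}(t,v)=\int_s^{s+t}H\big(v+g(\cdot-s)\big)\,dW .$$
By (3.1), the map $W\mapsto W^{s,g}$ is continuous on $\mathcal W$. If $\tilde q_t=q_{s+t}-g(t)$, then
$$\int_s^{s+t}H(q)\,dW=\int_0^tH(\tilde q)\,dW^{s,g}. \tag{3.3}$$
This is clear for smooth $W$ and follows in general by approximation.

A *frame* is a triple $(s,a,b)$. To view an orbit in this frame, we set
$$g(t)=a+\psi(b)t,\qquad\tilde q_t=q_{s+t}-g(t),\qquad\tilde p_t=p_{s+t}-b .$$
By (3.3), the pair $(\tilde q,\tilde p)$ solves (3.2) with $\tilde\psi=\psi(b+\cdot)-\psi(b)$ and $\tilde W=W^{s,g}$. Two successive changes of frame amount to a single one.

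## 4 Convergence to the stochastic flow

### 4.1 Reformulation of the equilibrium equation

Let $F=-\mathbf E\zeta(0)+f\varepsilon^2$. The region below a graph $y=u(x)$ is at rest for (1.1) if and only if
$$\Big(\frac{u'}{\sqrt{1+u'^2}}\Big)'=-f\varepsilon^2-\xi(x,u). \tag{4.1}$$
Put $t=\varepsilon x$, $q=u$ and $p=\varepsilon^{-1}u'/\sqrt{1+u'^2}$, and define
$$W_\varepsilon(t)=\varepsilon^{-1}\int_0^{t/\varepsilon}\xi(x,\cdot)\,dx\in\mathcal B .$$
Let $\psi_\varepsilon$ be the $C^1$ function that equals $p/\sqrt{1-\varepsilon^2p^2}$ for $|p|\le\varepsilon^{-1/2}$ and is affine on the two remaining half-lines. Then $1\le\psi_\varepsilon'\le(1-\varepsilon)^{-3/2}$.

We call the flow of (3.2) with $(W_\varepsilon,\psi_\varepsilon)$ the *$\varepsilon$-flow*. Its orbits are solutions of (4.1) as long as $|p|\le\varepsilon^{-1/2}$. They exist for all time, since
$$|\dot p|\le C\nu/\varepsilon. \tag{4.2}$$

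### 4.2 Convergence of the noise

**Lemma 4.1.** *For each $j$ and each compact interval $I$ there is $C$ such that, in every frame and for all $h,\lambda>0$,*
$$\mathbf P\Big(\sup_{t\le h}\|\tilde W_\varepsilon(t)\|_{C^j(I)}>\lambda\Big)\le C\exp\big(-C^{-1}\min\{\lambda^2/h,\ \lambda/\nu\}\big).$$

*Proof.* By stationarity we may assume that
$$\tilde W_\varepsilon(t,v)=\varepsilon^{-1}\int_0^{t/\varepsilon}\xi(x,\mu x+v)\,dx,\qquad\mu=\varepsilon\psi_\varepsilon(b). \tag{4.3}$$
Fix $i$ and $v$, and split the integral for $\partial_v^i\tilde W_\varepsilon(t,v)$ into unit intervals. The terms are centred and bounded by $C\nu$. By (2.1), each has variance at most $C\varepsilon^{-2}\alpha^2c=C\varepsilon$. The even terms are independent, and so are the odd terms. The inequalities of Bernstein and Doob give
$$\Big\|\sup_{t\le h}|\partial_v^i\tilde W_\varepsilon(t,v)|\Big\|_m\le C(\sqrt{mh}+m\nu),\qquad m\ge2 .$$
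Now use the embedding $\|g\|_{C^j(I)}\le C\sum_{i\le j+1}\int_I|g^{(i)}|$ and Minkowski's inequality. They give the same moment bound for $\sup_{t\le h}\|\tilde W_\varepsilon(t)\|_{C^j(I)}$. Apply Markov's inequality and optimize in $m$. ∎

**Proposition 4.2.** *For any sequence of frames with $|b|\le\varepsilon^{-1/2}$, the paths $\tilde W_\varepsilon$ converge in law in $\mathcal W$ to the Gaussian field $W$ with covariance $\min\{t,t'\}\Gamma(v-v')$.*

*Proof.* The increments of $\tilde W_\varepsilon$ after a given time form the noise in another frame. Thus Lemma 4.1 bounds the oscillation in $C^j(I)$ on every time interval of length $h$. For fixed $\lambda$, this bound is $o(h)$ if we first let $\nu\to0$ and then $h\to0$. Since $j$ and $I$ are arbitrary, the Arzelà–Ascoli theorem gives tightness.

In (4.3) we have $\mu\to0$, so the covariances converge to those of $W$. The finite-dimensional distributions are those of sums of $1$-dependent variables. These variables are uniformly $O(\nu)$, and their variances have bounded sum. The central limit theorem for such arrays [Or] identifies the limit. ∎

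We call the flow of (3.2) with this $W$ and $\psi(p)=p$ the *limit flow*. For $f=0$ it is (1.3).

**Lemma 4.3.** *Let $s\ge0$ and let $g$ be a polynomial of degree at most two. The map $(q,p)\mapsto(q_{s+\cdot}-g,\ p_{s+\cdot}-\dot g)$ transforms the limit flow with force $f$, started at time $s$, into a copy of the limit flow with force $f+\ddot g$.*

*Proof.* The Riemann sums show that $W^{s,g}$ is centred Gaussian with the same covariance as $W$. Now use (3.3). ∎

By Proposition 4.2, Lemma 4.1 also holds for $W$, in every frame, with $\nu=0$.

### 4.3 Convergence of the flow

Fix $f$ and an integer $T\ge1$. Given a frame, let $R$ be the supremum of $|\tilde p_t|$ over $t\le T$ and over orbits with $(\tilde q_0,\tilde p_0)\in Q$.

**Lemma 4.4.** *There is $C$ such that eventually, in every frame,*
$$\mathbf P(R>r)\le C\exp\big(-C^{-1}r\min\{r^{1/2},\nu^{-1}\}\big)\qquad(r>0).$$
*The same holds for the limit flow, with $\nu=0$.*

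*Proof.* We give one argument for $r\le C_0/\nu$ and another for $r>C_0/\nu$. The constant $C_0$ is chosen in the second.

Let $N$ be a large integer. Relative to the given frame, consider the frames $(j/N,a,b)$ with integers
$$0\le j<NT,\qquad|a|\le5T^2N^2,\qquad|b|\le2TN^2 .$$
Suppose that in each of them $\sup_{t\le1/N}\|\tilde W(t)\|_{C^1[-3,3]}\le N/10$.

Take an orbit that starts in $Q$ in one of these frames. While $t\le1/N$ and $|\tilde p|\le N$, we have $\int_0^t|\dot{\tilde q}|\le2$ and $|\tilde q|\le3$. By (3.1),
$$|\tilde p_t-\tilde p_0|\le|f|/N+3N/10\le N/2 .$$
Hence $|\tilde p|$ does not reach $N$, and the estimate holds up to time $1/N$. By induction on $j$, every orbit starting in $Q$ in the given frame satisfies $|\tilde p|\le TN^2$ and $|\tilde q|\le3T^2N^2$ up to time $T$. Lemma 4.1 now gives
$$\mathbf P(R>TN^2)\le CN^5\exp\big(-C^{-1}\min\{N^3,N/\nu\}\big).$$
This proves the claim for $r\le C_0/\nu$, and for all $r$ when $\nu=0$.

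Now let $r>C_0/\nu$ be an integer. Suppose that an orbit first reaches $|\tilde p|=r$ at a time $t_*\le T$. Until then $|\dot{\tilde q}|\le2r$. The integers
$$k_j=\lfloor\tilde q(\min\{j/r,t_*\})\rfloor,\qquad0\le j\le rT,$$
therefore form one of at most $2\cdot7^{rT}$ sequences. Moreover $|\tilde q_t-k_j|\le3$ for $j/r\le t\le\min\{(j+1)/r,t_*\}$.

Each sequence defines a deterministic tube in the $(x,y)$ plane, with horizontal length $T/\varepsilon$ and vertical sections of length $6$. Let $X$ be the measure of the set of $x$ whose section meets $\{\zeta\ne0\}$. It is a sum of $1$-dependent variables in $[0,1]$, and $\mathbf EX\le Cc/\varepsilon=C\nu^{-2}$. Separating even and odd terms gives $\mathbf Ee^X\le\exp(C\nu^{-2})$.

For the tube that contains the orbit, (2.1) gives $r\le C/\nu+C\nu X$. If $C_0$ is large, then $X\ge r/(C\nu)$. Hence
$$\mathbf P(R\ge r)\le2\cdot7^{rT}\exp\big(C\nu^{-2}-r/(C\nu)\big).$$
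For large $C_0$ and small $\nu$, this is at most $2\exp(-r/(2C\nu))$. ∎

Covering the plane by unit squares, we see that almost surely every orbit of the limit flow exists for all time. Propositions 3.1 and 4.2 and the continuous mapping theorem give the following.

**Theorem 4.5.** *Viewed in any sequence of frames with $|b|\le\varepsilon^{-1/2}$, the $\varepsilon$-flow converges in law to the limit flow with the same force, locally uniformly in time and in the initial condition.*

## 5 Characterizing the critical force

### 5.1 A first moment bound

Tile the $(q,p)$ plane by closed rectangles of width $w$ and height $h$, which we call *cells*. The cell $D$ has centre $(a_D,b_D)$, and $D_0$ is centred at the origin. Fix a block length $T$. For the orbits that lie in $D$ at time $kT$, viewed in the frame $(kT,a_D,b_D)$, put
$$G=\sup\tilde p_T,\qquad R=\sup\,\sup_{t\le T}|\tilde p_t| .$$
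At each time in the block, these orbits lie in a rectangle with sides $w+4TR$ and $2R$. The cells that they occupy, together with their neighbours, therefore number at most
$$C_1(1+TR/w)(1+R/h), \tag{5.1}$$
where $C_1\ge1$ is an absolute constant.

Suppose that $\mathcal N_k(D)$ are random sets of cells, that the families $\mathcal N_k(\cdot)$ are independent for different $k$, and that
$$\mathbf E\sum_{D'\in\mathcal N_k(D)}e^{\beta(b_{D'}-b_D)}\le Z\qquad\text{for all }k\text{ and }D .$$
Set $\mathcal G_0=\{D_0\}$ and $\mathcal G_{k+1}=\bigcup_{D\in\mathcal G_k}\mathcal N_k(D)$. By induction,
$$\mathbf E\sum_{D\in\mathcal G_k}e^{\beta b_D}\le Z^k. \tag{5.2}$$

The rest of this section concerns the limit flow. By Lemma 4.3, the law of $(G,R)$ does not depend on $k$ or $D$.

**Lemma 5.1.** *Let $\beta>0$ and $Z=C_1\mathbf E[(1+TR/w)(1+R/h)e^{\beta(G+h/2)}]$. Then*
$$\mathbf E\sup\big\{e^{\beta p_t}:\ (q_0,p_0)\in D_0,\ kT\le t\le(k+1)T\big\}\le Z^k\,\mathbf Ee^{\beta R}.$$

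*Proof.* Let $\mathcal N_k(D)$ consist of the cells that meet the image of $D$ under the flow from $kT$ to $(k+1)T$. Apply (5.2), and use the independence of $\mathcal G_k$ and the flow after time $kT$. ∎

### 5.2 Bounds on the constant

Take $w=h=T=\beta=1$ in Lemma 5.1. All the expectations are finite by Lemma 4.4. The symmetry $(q,p,f)\mapsto(-q,-p,-f)$ gives the same bound for $-p$. Hence for each force there is $K$ such that
$$\mathbf E\exp\big(\sup\{|p_t|:\ (q_0,p_0)\in Q,\ t\le T\}\big)\le e^{KT}\qquad(T\ge1). \tag{5.3}$$
In particular $\Lambda<\infty$.

**Lemma 5.2.** *For $f=0$, let $(q,p)$ and $(q',p')$ be the orbits from $0$ and from $z\ne0$. Then $m(z)=\mathbf E(p_1'-p_1)_+>0$.*

*Proof.* The orbits are adapted. The Riemann sums for (3.1) therefore show that $p$ and $p'$ are continuous martingales. They also show that $X=q'-q$ and $Y=p'-p$ satisfy
$$\dot X=Y,\qquad d\langle Y\rangle=2(\Gamma(0)-\Gamma(X))\,dt .$$
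Since $Y_+$ is a submartingale, it suffices to show that with positive probability $Y$ becomes positive before time $1$.

Since $z\ne0$, there is $s<1/2$ with $\mathbf P(X_s\ne0)>0$. Condition on the past at time $s$, with $X_s\ne0$. Put $y=|Y_s|+1$ and $t_0=\min\{1/2,|X_s|/(2y)\}$. As long as $|Y|\le y$ and $t\le s+t_0$, we have $|X|\ge|X_s|/2$. By (2.2), during this time $d\langle Y\rangle/dt\ge\gamma$ for some $\gamma>0$.

Write $Y$ after time $s$ as a time-changed Brownian motion started from $Y_s$. With positive probability, this Brownian motion leaves $(-y,y)$ through $y$ before time $\gamma t_0$. On that event $Y$ reaches $y$ before time $s+t_0$. ∎

**Proposition 5.3.** $\Lambda>0$.

*Proof.* We follow the idea of [CSS, SS]. By Fatou's lemma $m$ is lower semicontinuous, so $m_0=\min_{|z|=1/2}m(z)>0$.

Take $f=0$. Let $M_n$ be the maximum of $p$ on the image of $Q$ at time $n$, attained at a point $z$. The image is connected and has area $1$, so it contains a point $z'$ with $|z'-z|=1/2$. Choose both points measurably and follow their orbits for one unit of time. Then
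$$M_{n+1}\ge p_{n+1}+(p_{n+1}'-p_{n+1})_+ .$$
Independence of increments and Lemma 4.3 give $\mathbf EM_{n+1}\ge\mathbf EM_n+m_0$. Hence $\mathbf EA_n\ge m_0n$.

By (5.3), $\|A_n\|_2=O(n)$. So $\mathbf P(A_n>an)$ can tend to zero only if $a\ge m_0$. ∎

### 5.3 Straight orbits at the critical force

The definition of $\Lambda$ says only that smaller accelerations are not exponentially unlikely. To build barriers, we need events of probability close to one.

**Theorem 5.4.** *Let $\theta,\delta\in(0,1)$. There are arbitrarily large $T$ for which, with probability greater than $1-\delta$, the limit flow with force $\Lambda$ has an orbit satisfying $|q_t|<\theta T^2$ for all $t\in[0,T]$.*

*Proof.* Suppose that this probability is at most $1-\delta$ for all large $T$. We will show that the infimum in (1.4) is smaller than $\Lambda$.

Let $n$ be a large integer and put
$$\sigma=\frac{\theta}{5n^2},\qquad S=nT,\qquad h=\sigma S,\qquad w=\sigma S^2 .$$
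We use force $\Lambda$, blocks of length $S$, and cells with sides $w$ and $h$. We first fix $n$ and then let $T\to\infty$.

*Step 1.* We claim that there is $K'$, independent of $n$, with the following property. On an event $\mathcal E$ whose complement has probability exponentially small in $S$, every orbit starting in $D_0$ satisfies
$$|p_t|\le K'S\quad\text{and}\quad p_t-p_s\le h\qquad\text{for all }0\le s\le t\le S. \tag{5.4}$$

Cover $D_0$ by $O(S^3)$ unit squares. By Lemma 4.3 and (5.3), for large $S$,
$$\mathbf Ee^{R}\le e^{(K+2)S}. \tag{5.5}$$
This gives the first bound, with $K'=K+3$. When it holds, the orbits stay in a fixed union of $O(S^3)$ unit squares.

Fix one of these squares and an integer $j\le S$. By Lemma 4.3, the orbits in that square at time $j$ satisfy
$$p_{j+u}-p_j\le\tilde A_u-\Lambda u+\tfrac12,$$
where $\tilde A$ is a copy of the process $A$.

The event $\sup_{u\le S}(A_u-\Lambda u)>h/4$ has exponentially small probability. To see this, apply (1.4) with $a=\Lambda+\sigma/16$ at the positive multiples of $h/(8\Lambda+8)$ up to $2S$, and use the monotonicity of $A$ in between. By (5.3), the event that $p$ changes by more than $h/2$ during $[j,j+1]$ also has exponentially small probability. A union bound, with $j=\lfloor s\rfloor$, proves (5.4).

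*Step 2.* Consider $G$ for the cell $D_0$. On $\mathcal E$ we have $G\le3h/2$.

Suppose that $\mathcal E$ occurs and $G\ge-2h$. By (5.4), an orbit attaining $G$ satisfies $-3h\le p_t\le3h/2$ on $[0,S]$. Hence $|q_t|\le4\sigma S^2<\theta T^2$ there. So each of the $n$ intervals $[jT,(j+1)T]$ carries an orbit as in the statement. These $n$ events are independent, and therefore
$$\mathbf P(\mathcal E,\ G\ge-2h)\le(1-\delta)^n .$$

*Step 3.* Put $N=C_1(1+K'/\sigma)^2$ and $\beta=h^{-1}\log(4N)$. The constant in Lemma 5.1 is
$$Z=C_1\mathbf E\big[(1+R/h)^2e^{\beta(G+h/2)}\big].$$
By (5.5) and Jensen's inequality, every exponential moment of $R/S$ stays bounded as $S\to\infty$. Since $G\le R$, the Cauchy–Schwarz inequality shows that $\mathcal E^c$ contributes $o(1)$ to $Z$.

On $\mathcal E$ we have $C_1(1+R/h)^2\le N$. The exponential factor is at most $(4N)^2$, and it is at most $(4N)^{-1}$ when $G<-2h$. By Step 2,
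$$Z\le16N^3(1-\delta)^n+\tfrac14+o(1).$$
Since $N=O(n^4)$, we can fix $n$ and then $T$ so that $Z\le1/2$ and $Q\subset D_0$.

*Step 4.* By Lemma 4.3, passing from force $\Lambda$ to force $0$ replaces $p_t$ by $p_t+\Lambda t$. Lemma 5.1 then gives
$$\mathbf Ee^{\beta A_{kS}}\le C\sum_{j<k}2^{-j}e^{\beta\Lambda(j+1)S}\le Ck\,e^{\beta\Lambda'kS},\qquad\Lambda'=\max\Big\{0,\ \Lambda-\frac{\log2}{\beta S}\Big\}.$$
Since $A$ is nondecreasing, $\mathbf P(A_t>at)$ decays exponentially in $t$ for every $a>\Lambda'$. But $\Lambda'<\Lambda$ by Proposition 5.3. This contradicts (1.4). ∎

## 6 Pinning

*Proof of Theorem 2.3(a).* Put $\eta=\Lambda-f>0$. Choose $\delta$ so that (P1) and (P2) apply to every $8$-dependent site percolation with marginals at least $1-\delta$. Apply Theorem 5.4 with $\theta\le\eta/40$. Write $T=2L$ and $h=\eta L^2/10$, and take $T$ so large that $h\ge1$.

By Lemma 4.3, with probability greater than $1-\delta$ the limit flow with force $f$ has an orbit such that
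$$\big|q_t-\tfrac12\eta(t-L)^2\big|<h\qquad\text{for }0\le t\le2L .$$
This remains true if we also require $|p_t|<P$, for a large constant $P$. The condition defines an open set of flows. By Theorem 4.5, eventually it has probability greater than $1-\delta$ for the $\varepsilon$-flow. Eventually also $P\le\varepsilon^{-1/2}$, so these orbits solve (4.1).

Call $(i,j)\in\mathbb Z^2$ open if there is a solution of (4.1) which, in the variables $(t,q,p)$, satisfies
$$|p_t|<P,\qquad\big|q_t-\tfrac12\eta(t-iL)^2-jh\big|<h\qquad\text{for }|t-iL|\le L .$$
By stationarity, each site is open with probability greater than $1-\delta$. Its state depends only on the medium in the rectangle
$$|\varepsilon x-iL|\le L,\qquad(j-1)h\le y\le(j+6)h .$$
The percolation is therefore $8$-dependent. Almost surely there are open sites $(i,j_i)$ as in (P2). Let $q^i$ be corresponding solutions.

We have
$$q^i(iL)<(j_i+1)h,\qquad q^{i\pm1}(iL)>(j_{i\pm1}+4)h\ge(j_i+3)h .$$
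Define $g(x)=\min\{q^i(\varepsilon x),q^{i+1}(\varepsilon x)\}$ for $iL\le\varepsilon x\le(i+1)L$. By the inequalities above, $g(x)=q^i(\varepsilon x)$ near $\varepsilon x=iL$. Thus $g$ is Lipschitz, $g\ge1$, and $g$ is locally the minimum of at most two solutions of (4.1).

Let $\omega=1$ on $\{y<g(x)\}$ and $\omega=-1$ elsewhere. By (V2), $\omega$ is locally a minimum of supersolutions, so it is a supersolution. It lies above $\phi(0,\cdot)$. By (V1), $\{\phi(\tau,\cdot)\ge0\}\subset\{y<g(x)\}$ for all $\tau$. ∎

## 7 Ballistic motion

We show that above the critical force, all equilibrium curves in a large region bend towards the slipped side. We then use these curves to enlarge a slipped disc.

### 7.1 All equilibria bend

Put $T_1=\varepsilon^{-1/4}$.

**Proposition 7.1.** *Let $f>\Lambda$. There is $\eta>0$ such that eventually, with probability at least $1-\exp(-\eta T_1^{1/2})$, every orbit of the $\varepsilon$-flow starting in $Q$ satisfies*
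$$|p_t|\le\varepsilon^{-1/2}\quad(0\le t\le2T_1),\qquad q_t\le-\eta T_1^2\quad(T_1/2\le t\le2T_1).$$

*Proof.* We use unit cells, and first consider the limit flow. Fix $a\in(\Lambda,f)$. By Lemma 4.3, $G$ is stochastically dominated by $A_T-fT$. For $0<\beta\le1/4$, (5.3) and the inequalities of Jensen and Cauchy–Schwarz give
$$\mathbf Ee^{2\beta G}\le e^{-2\beta(f-a)T}+\mathbf P(A_T>aT)^{1/2}e^{2\beta KT}.$$
For small $\beta$, this decays exponentially in $T$. Also $\|R\|_4=O(T)$. So we can fix $\beta$ and an integer $T$ such that
$$C_1\mathbf E\big[(1+TR)(1+R)e^{\beta(G+2)}\big]<\tfrac12. \tag{7.1}$$
Lemma 4.4 gives uniform integrability. By Theorem 4.5, therefore, (7.1) eventually holds for the $\varepsilon$-flow, in every block and for every cell with $|b_D|\le\varepsilon^{-1/2}$.

For such a cell, take its image under the $\varepsilon$-flow from time $kT$ to time $(k+1)T-\varepsilon$. Let $\mathcal N_k(D)$ consist of the cells meeting this image, together with their neighbours. For all other cells let $\mathcal N_k(D)$ be empty.

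Different values of $k$ involve strips of the medium at distance at least $1$, so the families are independent. By (4.2), $p$ changes by $o(1)$ in time $\varepsilon$. Hence $b_{D'}-b_D\le G+2$ for $D'\in\mathcal N_k(D)$. By (5.1) and (7.1), the bound (5.2) holds with $Z=1/2$.

Consider the following two events.

1. $R\le T_1^{1/2}$ for all blocks $k\le2T_1$ and all cells with $|a_D|,|b_D|\le\varepsilon^{-1}$.
2. $b_D\le T_1^{1/2}-k\beta^{-1}\log2$ for all $k\le2T_1$ and all $D\in\mathcal G_k$.

By Lemma 4.4 and (5.2), the probability that either fails is at most $\varepsilon^{-C}\exp(-C^{-1}T_1^{1/2})$. Suppose that both occur.

By the first event and induction over the blocks, an orbit from $Q$ satisfies
$$|p_t|\le CT_1^{3/2}=C\varepsilon^{-3/8},\qquad|q_t|\le CT_1^{5/2}=C\varepsilon^{-5/8}\qquad(t\le2T_1).$$
In particular, it moves by $o(1)$ during the last $\varepsilon$ of each block. So at time $kT$ it lies in a cell of $\mathcal G_k$. The two events together give
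$$p_t\le3T_1^{1/2}-\eta_1t,\qquad\eta_1=\frac{\log2}{\beta T}.$$
Integrating $\dot q=\psi_\varepsilon(p)$, we obtain
$$q_t\le CT_1-\tfrac12\eta_1\big(t-CT_1^{1/2}\big)^2\qquad(T_1/2\le t\le2T_1).$$
This proves the proposition. ∎

Now fix $f>f'>\Lambda$, and let $F>F'$ be the corresponding applied forces. An *equilibrium arc* is a curve $\gamma$, with an orthonormal pair $(\mathbf e,\mathbf n)$ of either orientation, that solves
$$\gamma'=\mathbf e,\qquad\mathbf e'=-(F'+\zeta(\gamma))\,\mathbf n,\qquad\mathbf n'=(F'+\zeta(\gamma))\,\mathbf e .$$
With $\mathbf n$ as outward normal, its curvature is $F'+\zeta$. Replacing $\mathbf e(0)$ by $-\mathbf e(0)$ reverses the parametrization.

Put $\ell=T_1/\varepsilon$ and $\rho=\varepsilon^{-3}$, so that $\ell^2/\rho\to0$. Call a point $z$ *good* if every equilibrium arc with $\gamma(0)\in B(z,4\rho)$ satisfies
$$|\mathbf e(s)-\mathbf e(0)|\le\tfrac14\quad(0\le s\le\ell),\qquad(\gamma(\ell)-\gamma(0))\cdot\mathbf n(0)\le-1. \tag{7.2}$$
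This depends only on the medium in $B(z,5\rho)$.

**Lemma 7.2.** *The probability that $z$ is good tends to $1$.*

*Proof.* Consider Cartesian coordinate systems of both orientations, with origins in $\frac18\mathbb Z^2\cap B(z,5\rho)$ and with directions in an $\varepsilon/8$-net of the circle. There are $O(\varepsilon^{-7})$ of them. By isotropy, with probability tending to $1$, the conclusion of Proposition 7.1 for $f'$ holds in all of them.

Given an arc, choose a system with origin within $1/8$ of $\gamma(0)$ and axes within angle $\varepsilon/8$ of $(\mathbf e(0),\mathbf n(0))$. The curvature of the arc is $O(\varepsilon\nu)$. Hence it crosses the vertical axis at a parameter $|s|\le1/4$, with $(q,p)\in Q$.

From there on it is a graph of slope $O(\varepsilon^{1/2})$ over $0\le x\le2\ell$. This gives the first part of (7.2). The point $\gamma(\ell)$ has abscissa in $[\ell/2,2\ell]$ and ordinate at most $-\eta T_1^2$. So eventually
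$$(\gamma(\ell)-\gamma(0))\cdot\mathbf n(0)\le\varepsilon\ell-\tfrac12\eta T_1^2=T_1-\tfrac12\eta T_1^2\le-1 .\qquad∎$$

### 7.2 Growth of a slipped disc

**Lemma 7.3.** *There is a deterministic time $\tau_*$, depending on $\alpha$ and $c$, with the following property. If $z$ is good and $B(z,2\rho)\subset\Omega(\tau_0)$, then $B(z,4\rho)\subset\Omega(\tau)$ for all $\tau\ge\tau_0+\tau_*$.*

*Proof.* Take $z=0$. For $\lambda\in[\rho,4\rho]$ and a unit vector $u$, let $\gamma_{\lambda,u}$ be the equilibrium arc with $\gamma(0)=\lambda u$, $\mathbf n(0)=u$ and $\mathbf e(0)=u^\perp$.

Apply (7.2) in both directions. The first part shows that $\gamma_{\lambda,u}([-\ell,\ell])$ is a graph in polar coordinates, with $\mathbf n$ pointing away from the origin. The second part shows that
$$|\gamma_{\lambda,u}(\pm\ell)|^2\le\lambda^2-2\lambda+\ell^2<\lambda^2. \tag{7.3}$$
Define the compact set
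$$E_\lambda=\{r\gamma_{\lambda,u}(s):\ 0\le r\le1,\ |s|\le\ell,\ |u|=1\}.$$
Then $B(0,\lambda)\subset E_\lambda\subset B(0,\lambda+\ell)$.

By Gronwall's inequality, $|\partial_\lambda\gamma_{\lambda,u}(s)|\le M_*$ for $|s|\le\ell$, with $M_*$ deterministic. Choose a smooth nondecreasing function $\lambda(\tau)$ such that
$$\lambda(\tau_0)=\rho,\qquad M_*\dot\lambda\le F-F',\qquad\lambda(\tau)=4\rho\ \text{ for }\tau\ge\tau_0+\tau_* .$$
This is possible for a large deterministic $\tau_*$. Each moving arc $\gamma_{\lambda(\tau),u}$ then has normal velocity at most $F-F'=-\kappa+F+\zeta$.

We claim that the upper semicontinuous function $\omega(\tau,\cdot)=1_{E_{\lambda(\tau)}}$ is a subsolution. It suffices to consider a point $(\tau,z')$ near which $\omega$ is not constant. At such a point, $z'=r\gamma_{\lambda(\tau),u}(s)$ for some $r,s,u$, and $|z'|\ge\lambda(\tau)$. By (7.3), $|s|<\ell$. Also $r=1$, since otherwise $\omega=1$ nearby.

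Near $(\tau,z')$, therefore, $\omega$ is at least the indicator of the closed inner side of the moving arc $\gamma_{\lambda(\cdot),u}$, with equality at $(\tau,z')$. That indicator is a subsolution by (V2). A test function touching $\omega$ from above at $(\tau,z')$ also touches the indicator from above. This proves the claim.

The compact set $E_\rho$ lies in $\Omega(\tau_0)$, so $\phi(\tau_0,\cdot)\ge m$ on it for some $m>0$. Applying (V1) to $(1+m)\omega-1$ gives $E_{\lambda(\tau)}\subset\Omega(\tau)$ for all $\tau\ge\tau_0$. ∎

*Proof of Theorem 2.3(b).* Call an edge of $\rho\mathbb Z^2$ open if both of its endpoints are good. The range of dependence of this percolation is bounded by an absolute constant. By Lemma 7.2 and (P1), eventually it dominates independent percolation with parameter $3/4$. We apply (P3) to the latter.

Its infinite cluster contains a vertex $z$ with $B(z,2\rho)\subset\Omega(0)$. If $z'$ is a neighbour of $z$, then $B(z',2\rho)\subset B(z,4\rho)$. So we may apply Lemma 7.3 repeatedly along open paths. A vertex $z'$ joined to $z$ by an open path of length $k$ satisfies
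$$B(z',4\rho)\subset\Omega(\tau)\qquad\text{for all }\tau\ge(k+1)\tau_* .$$
By (P3), for all large $m$ and all $\tau\ge4Mm\tau_*$, the set $\Omega(\tau)$ contains a circuit surrounding $[-m\rho,m\rho]^2$. Hence the line is ballistic. ∎

Together with Sections 5.2 and 6, this completes the proof of Theorem 2.3.
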